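\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[Irregular Sasaki--Einstein structures]
{Five-manifolds with only irregular Sasaki--Einstein structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
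We show that there are infinitely many closed $5$-manifolds which carry a
Sasaki--Einstein structure, but no quasi-regular one. For this we classify the
cones of those Sasaki--Einstein structures on $S^2\times S^3$ which are
invariant under a free action of the binary icosahedral group. After dividing
by a further cyclic group, the first Pontryagin class restricts the field of
definition of the Reeb field. In particular, every Sasaki--Einstein metric on
our manifolds has a volume which is an irrational multiple of $\pi^3$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Many manifolds are known to admit Sasaki--Einstein metrics because they are
Seifert bundles over K\"ahler--Einstein Fano orbifolds (\cite{BG00},
\cite{BGN03}, \cite{Kol05}, \cite{Kol07}). The structures of this kind are
called quasi-regular, and Cheeger and Tian conjectured that there are no others
\cite{CT94}.

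Gauntlett, Martelli, Sparks and Waldram disproved the conjecture by writing
down irregular structures on $S^2\times S^3$ \cite{GMSW04}. Further examples
come from the toric existence theorem of Futaki, Ono and Wang \cite{FOW09}.
Using the stability criterion of Collins and Sz\'ekelyhidi \cite{CS19},
S\"u\ss{} found continuous families of non-toric ones on connected sums of
copies of $S^2\times S^3$ \cite{Sue21}.

However, all of these connected sums carry quasi-regular Sasaki--Einstein
structures as well. So a weaker form of the conjecture remains: \emph{does every
closed manifold with a Sasaki--Einstein structure admit a quasi-regular one?}
A positive answer would reduce the existence problem on a given manifold to a
problem about Fano orbifolds. Without the Einstein condition the answer is
positive by a theorem of Rukimbira \cite{Ruk95}. It is also known that topology
can force quasi-regularity, as it does on $S^5$ \cite{Sue21}. To our knowledge
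no manifold was known whose topology forces irregularity.

We answer the question in the negative. For every integer $n>1$ coprime to $30$
we construct a closed $5$-manifold with fundamental group of order $120n$ which
admits Sasaki--Einstein structures, all of them irregular
(theorem~\ref{thm:main}). The metrics we start from are quotients of those in
\cite{GMSW04}. What is new is the control over all other Sasaki--Einstein
structures on the same smooth manifold. Our examples are not simply connected,
and in dimension $5$ this cannot be avoided. We do not treat higher dimensions.

Section~\ref{sec:se} collects the facts on Sasaki--Einstein manifolds which we
use, and section~\ref{sec:toric} describes the toric cones belonging to the
examples of \cite{GMSW04}.

In section~\ref{sec:dp} we classify certain log del Pezzo orbifolds with
icosahedral symmetry. It follows that on $S^2\times S^3$ only these cones are
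compatible with a free action of the binary icosahedral group.

In section~\ref{sec:cyclic} we compute a diffeomorphism invariant of cyclic
quotients of their links. Section~\ref{sec:examples} combines both results and
gives the examples.

\section{Sasaki--Einstein manifolds}
\label{sec:se}
General references for this section are \cite{BG08} and \cite{Spa11}. We write
$\mu_m\subset S^1$ for the group of $m$-th roots of unity.

Let $L$ be a closed connected $5$-manifold. A \emph{Sasakian structure} on $L$
consists of a metric $g$ and a complex structure $J$ on
$X^\circ=\RR_{>0}\times L$ such that $dr^2+r^2g$ is K\"ahler. It is
\emph{Sasaki--Einstein} if this K\"ahler metric is Ricci-flat. The \emph{Reeb
field} $\xi=J(r\partial_r)$ is a holomorphic Killing field tangent to
$L=\{r=1\}$. The closure of its flow in the isometry group of $L$ is a compact
torus $T$, which commutes with every automorphism of the structure.

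\begin{defn}
The structure is \emph{quasi-regular} if $\dim T=1$ and \emph{irregular}
otherwise.
\end{defn}

A Sasaki--Einstein manifold has a finite fundamental group, and its structure is
quasi-regular if and only if the lift to the universal cover is. For the rest of
this section $L$ is simply connected and Sasaki--Einstein.

A function or form $f$ on $X^\circ$ has \emph{weight} $\lambda$ if its Lie
derivative along $\xi$ is $i\lambda f$. The \emph{cone} $X=X^\circ\cup\{0\}$ is
a normal affine variety, whose coordinate ring $R$ is spanned by the holomorphic
functions having a weight. On $X^\circ$ there is a non-zero parallel holomorphic
$3$-form $\Omega$. It is unique up to a scalar and has weight $3$.

We need two results on the Reeb field. The first one is the Lichnerowicz
obstruction.

\begin{thm}[\cite{GMSY07}]
\label{thm:lich}
If $L$ is not the round sphere, then there is no non-constant holomorphic
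function of weight $\leq 1$ on $X^\circ$.
\end{thm}

For the second one let $\TT\supset T$ be an algebraic torus acting on $X$.
Consider those $\xi'$ in the Lie algebra of its maximal compact subgroup for
which all non-constant eigenfunctions in $R$ have positive weight. If
$R=\bigoplus R_\lambda$ is the decomposition by $\xi'$-weights, we set
\[
V(\xi')=\lim_{t\to 0^+}t^3\sum_\lambda e^{-t\lambda}\dim R_\lambda .
\]

\begin{thm}[\cite{MSY08}, see also \cite{FOW09}, \cite{CS19}]
\label{thm:msy}
We have $\vol(L,g)=\pi^3V(\xi)$. Moreover, $\xi$ is a critical point of the
restriction of $V$ to the set of those $\xi'$ for which $\Omega$ has weight $3$.
\end{thm}

Whether the structure is quasi-regular or not, we may pass to a quotient
surface. Choose a rational vector $\xi'$ in the Lie algebra of $T$ which is
close to $\xi$. It is the Reeb field of a quasi-regular Sasakian structure with
the same cone, which need not be Einstein. It generates a circle $S^1\subset T$
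acting effectively and locally freely on $L$, and
\[
\cS=L/S^1=X^\circ/\CC^*
\]
is a projective orbifold. We call it a \emph{quotient orbifold} of $L$. Its
underlying surface is denoted by $S$ and its branch divisor by
$\Delta=\sum_C(1-\frac1{m_C})C$. Here $m_C$ is the order of the stabiliser over
a general point of the curve $C$.

\begin{rem}
\label{rem:quotient}
We will use the following standard properties.
\begin{enumerate}
\item $X^\circ$ is a principal $\CC^*$-bundle over $\cS$. Its functions of
degree $j$ are the sections of $\cL^j$ for an ample orbifold line bundle $\cL$.
\item The form $\Omega$ has some degree $k$, and $k>0$ because $\xi'$ is close
to $\xi$. Contracting $\Omega$ with the generator of the action gives
$K_\cS^{-1}\cong\cL^k$. Hence $-(K_S+\Delta)$ is ample. So $(S,\Delta)$ is a log
del Pezzo pair and $S$ is rational.
\item The orbifold fundamental group of $\cS$ is a quotient of $\pi_1(L)$ and
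therefore trivial. The rational Gysin sequence gives $b_2(S)=b_2(L)+1$.
\end{enumerate}
\end{rem}

\section{Toric cones}
\label{sec:toric}
Let $p,q$ be coprime integers with $|q|<p$. The pair $(1,0)$ is allowed.
Throughout the paper we set
\[
a=p-q,\qquad b=p+q,\qquad
U=(\CC^2\setminus 0)\times(\CC^2\setminus 0).
\]
Points of $U$ are written as $(z,w_1,w_2)$ with $z=(z_1,z_2)$. Since $p$ is
coprime to $a$ and $b$, the action
\begin{equation}
\label{eq:action}
t\cdot(z,w_1,w_2)=(t^pz,\;t^{-a}w_1,\;t^{-b}w_2)
\end{equation}
of $\CC^*$ on $U$ is free. The quotient $U/\CC^*$ is the complement of the
vertex in the affine toric threefold $X_{p,q}=\CC^4/\!\!/\CC^*$. Its link is
\[
Y^{p,q}=(S^3\times S^3)/S^1 .
\]
The group $\SU(2)$ acts on $z$, and $(\CC^*)^3$ acts by scaling $z$, $w_1$ and
$w_2$. So we obtain an action of the two-dimensional torus
$\TT=(\CC^*)^3/\CC^*$ on $X_{p,q}$.

\begin{thm}[\cite{GMSW04}, \cite{MS06}]
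\label{thm:ypq}
The manifold $Y^{p,q}$ is diffeomorphic to $S^2\times S^3$. It carries a
Sasaki--Einstein structure with cone $X_{p,q}$ and Reeb flow in $\TT$, which is
invariant under $\SU(2)\times(S^1)^3$.
\end{thm}

For $(p,q)=(1,0)$ this is the classical homogeneous structure. The calculation
behind the next statement is known from \cite{GMSW04} and \cite{MSY08}. We
repeat it in the form we need.

\begin{prop}
\label{prop:field}
Let $L$ be a Sasaki--Einstein manifold with cone $X_{p,q}$ whose Reeb flow lies
in $\TT$. Then
\[
\QQ\bigl(\vol(L)/\pi^3\bigr)=\QQ\bigl(\sqrt{4p^2-3q^2}\bigr),
\]
and $L$ is quasi-regular if and only if this field is $\QQ$.
\end{prop}

\begin{proof}
A vector in the Lie algebra of the compact part of $\TT$ is given by the weights
of $z,w_1,w_2$ modulo $(p,-a,-b)$. So we can write it uniquely as $(0,v_1,v_2)$.

The ring $R$ is spanned by the monomials $z_1^{i_1}z_2^{i_2}w_1^jw_2^k$ with
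$p(i_1+i_2)=aj+bk$. The pairs $(j,k)$ which occur are the non-negative points of
a sublattice of index $p$ in $\ZZ^2$. Each of them belongs to
$\frac{aj+bk}{p}+1$ monomials of weight $jv_1+kv_2$. Thus $V$ is defined for
$v_1,v_2>0$, and
\[
V=\frac1{p^2}\int_0^\infty\!\!\int_0^\infty(aj+bk)\,e^{-jv_1-kv_2}\,dj\,dk
 =\frac{av_2+bv_1}{p^2v_1^2v_2^2}.
\]
The contraction of $dz_1\wedge dz_2\wedge dw_1\wedge dw_2$ with the generator of
\eqref{eq:action} descends to a nowhere vanishing form of weight $v_1+v_2$. It
is a constant multiple of $\Omega$, since homogeneous units on $X$ are constant.
On the line $v_1+v_2=3$ we put $v_1=\frac32(1-s)$ and $v_2=\frac32(1+s)$ with
$|s|<1$. This gives
\[
V=\frac{16\,(p-qs)}{27p^2(1-s^2)^2}.
\]
By theorem~\ref{thm:msy} the Reeb field satisfies
\begin{equation}
\label{eq:critical}
3qs^2-4ps+q=0 .
\end{equation}
It is quasi-regular if and only if $s\in\QQ$. For $q=0$ we get $s=0$ and
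$V=\frac{16}{27}$. For $q\neq0$ we have $\QQ(s)=\QQ(\sqrt{4p^2-3q^2})$, and
\eqref{eq:critical} implies
\[
V=\frac{4q}{27p^2(s-s^3)},\qquad
s-s^3=\frac{4pq-4(4p^2-3q^2)s}{9q^2}.
\]
As $4p^2-3q^2\neq0$, it follows that $\QQ(V)=\QQ(s)$.
\end{proof}

\section{Del Pezzo orbifolds}
\label{sec:dp}
Let $G\subset\SU(2)$ be the binary icosahedral group. It is perfect, has order
$120$ and exponent $60$. A non-trivial action of $G$ on $\PP^1$ has an
icosahedral subgroup of $\PGL_2(\CC)$ as its image. The orbits of such a
subgroup have at least $12$ points, and its centraliser in $\PGL_2(\CC)$ is
trivial.

In this section we fix the following data.
\begin{itemize}
\item A Sasaki--Einstein structure on $L=S^2\times S^3$.
\item A free action of $G$ on $L$ by automorphisms of this structure.
\item A cyclic group $B$ of odd order, acting by automorphisms and commuting
with $G$.
\end{itemize}
We set $A=T\times B$. This is a compact abelian group, and like $G$ it has no
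subgroup of index two. We also fix a quotient orbifold $\cS$ of $L$. The group
$G\times A$ acts on $S$ and preserves $\Delta$.

A finite group acting freely on a circle is cyclic. Hence $L$ contains no
$G$-invariant circle, and in particular $G$ has no fixed point on $S$.

\subsection{Isotropy}
First we show that $S$ has no singularities. Our tool is the Smith inequality
\cite[Ch.~III]{Bre72}: if $\ell$ is a prime and a finite $\ell$-group $P$ acts
smoothly on $L$, then
\begin{equation}
\label{eq:smith}
\dim H^*(L^P;\FF_\ell)\leq\dim H^*(L;\FF_\ell)=4 .
\end{equation}

\begin{prop}
\label{prop:smooth}
The surface $S$ is a Hirzebruch surface $\Sigma_e$ with $e\geq0$. Every
component of $\Delta$ is a $G$-invariant smooth rational curve. If two
components $C\neq C'$ meet, then $m_C$ and $m_{C'}$ are coprime.
\end{prop}

\begin{proof}
The stabiliser in $S^1$ of a point of $L$ acts faithfully and complex linearly
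on a slice $\CC^2$. Let $P\subset S^1$ be a non-trivial subgroup of prime power
order. Then the components of $L^P$ are closed orientable manifolds of dimension
$1$ or $3$. Each of them contributes at least $2$ to the left hand side of
\eqref{eq:smith}, so there are at most two. Therefore $G$ preserves every
component, and none of them can be a circle.

Now consider a point with stabiliser $\mu_m$, and diagonalise the action on the
slice. We have just seen that every Sylow subgroup of $\mu_m$ acts trivially on
one of the coordinate axes. Hence $\mu_m=\mu_{m'}\times\mu_{m''}$ with coprime
$m',m''$, where each factor scales one coordinate only. It follows that $S$ is
smooth, that $\Delta$ has normal crossings, and that two branches of $\Delta$
through the same point have coprime multiplicities. Such branches cannot belong
to the same component, so the components are smooth.

Let $C$ be a component and $\ell$ a prime dividing $m_C$. By the local
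description the preimage $Z\subset L$ of $C$ is a component of $L^{\mu_\ell}$.
So $C$ is $G$-invariant. Moreover $H^1(C;\QQ)$ injects into $H^1(Z;\QQ)$. By
Poincar\'e duality the Betti numbers of $Z$ add up to at least $2+4g(C)$, and
\eqref{eq:smith} gives $g(C)=0$.

Finally, $S$ is a smooth rational surface with $b_2(S)=2$ by
remark~\ref{rem:quotient}.
\end{proof}

\subsection{Classification}
We use the ampleness of $-(K_S+\Delta)$ in two ways. For a fibre $F$ of a ruling
of $S$ it gives $\Delta\cdot F<2$. All coefficients of $\Delta$ are at least
$\frac12$, so
\begin{equation}
\label{eq:fibre}
C\cdot F\leq 3\qquad\text{for every component $C$ of $\Delta$.}
\end{equation}
For an arbitrary smooth rational curve $C\subset S$ adjunction gives
\begin{equation}
\label{eq:adjunction}
0<-(K_S+\Delta)\cdot C
=2+\frac{C^2}{m_C}-\sum_{C'\neq C}\Bigl(1-\frac1{m_{C'}}\Bigr)C\cdot C' .
\end{equation}

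\begin{lem}
\label{lem:section}
Let $S\to\PP^1$ be a $G$-equivariant ruling such that $G$ acts non-trivially on
the base. Then every component $C$ of $\Delta$ is a section.
\end{lem}

\begin{proof}
The curve $C$ is invariant, so it is not a fibre. By \eqref{eq:fibre} it has
degree $d\leq3$ over the base. Since $C$ is rational, there are at most
$2d-2\leq4$ branch points. They form a $G$-invariant set, which must be empty.
Hence $d=1$.
\end{proof}

\begin{prop}
\label{prop:orbifolds}
One of the following holds.
\begin{enumerate}
\item\label{item:toric} There is a ruling of $S$ with two disjoint sections
$C_1,C_2$ such that $\supp\Delta\subset C_1\cup C_2$. The group $A$ preserves
$C_1$, $C_2$ and every fibre.
\item\label{item:diagonal} We have $S=\PP^1\times\PP^1$ and
$\Delta=(1-\frac1m)C$, where $m\geq2$ and $C$ is a smooth curve of bidegree
$(1,1)$. The group $A$ acts trivially on $S$.
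\end{enumerate}
\end{prop}

\begin{proof}
Every ruling of $S$ is preserved by $G$ and by $A$. If $G$ acts non-trivially on
its base, then $A$ acts trivially there, because it commutes with $G$. As $G$
has no fixed point on $S$, we have three cases.

\smallskip\noindent
\textit{Case 1: $e>0$.} Let $C_1$ be the negative section. It is invariant, so
$G$ acts non-trivially on it and hence on the base. Let $C\neq C_1$ be a
component of $\Delta$. By lemma~\ref{lem:section} it is a section. Applying
\eqref{eq:adjunction} to $C_1$ gives $C\cdot C_1<4$. The set $C\cap C_1$ is
$G$-invariant, so it is empty. Thus $C\sim C_1+eF$ and $C^2=e$.

Suppose that there are two such components $C$ and $C'$. Then $C\cdot C'=e>0$.
Their intersection is invariant, so $e\geq12$. Their multiplicities are coprime,
so $\frac1{m_C}+\frac1{m_{C'}}\leq\frac56$. Now \eqref{eq:adjunction} leads to
the contradiction
\[
0<2-e\Bigl(1-\frac1{m_C}-\frac1{m_{C'}}\Bigr)\leq 2-\frac e6\leq0 .
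\]
So $\Delta$ has at most one component different from $C_1$. If it exists, it is
$A$-invariant and we call it $C_2$. Otherwise note that the sections disjoint
from $C_1$ form an affine space. The compact group $A$ acts affinely on it, and
we take a fixed point as $C_2$. We obtain (\ref{item:toric}).

\smallskip\noindent
\textit{Case 2: $e=0$ and $G$ acts non-trivially on exactly one factor,} say the
first. By lemma~\ref{lem:section} every component of $\Delta$ is the graph of a
$G$-invariant map from the first factor to the second. By \eqref{eq:fibre} this
map has degree at most $3$, so it is constant. Thus $\cS$ is the product of
$\PP^1$ and an orbifold sphere. Since $\cS$ is simply connected, this sphere has
at most two orbifold points, and $A$ fixes each of them. A compact abelian
subgroup of $\PGL_2(\CC)$ either fixes two points or is a Klein four-group. The
latter is not a quotient of $A$. Hence we can choose two $A$-fixed points on the
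second factor which include all orbifold points. This gives (\ref{item:toric}).

\smallskip\noindent
\textit{Case 3: $e=0$ and $G$ acts non-trivially on both factors.} Then $A$ acts
trivially on $S$. By lemma~\ref{lem:section} every component of $\Delta$ is the
graph of an equivariant isomorphism between the factors. Two such isomorphisms
differ by an element of the centraliser of an icosahedral group, so there is at
most one. We obtain (\ref{item:toric}) if $\Delta=0$ and (\ref{item:diagonal})
otherwise.
\end{proof}

\begin{thm}
\label{thm:classification}
There are coprime integers $p,q$ with $|q|<p$ and an isomorphism
$X\cong X_{p,q}$ under which $A$ acts through $\TT$. It induces an
$A$-equivariant diffeomorphism $L\cong Y^{p,q}$.
\end{thm}

\begin{proof}
\textit{Step 1.} We exclude case~(\ref{item:diagonal}) of
proposition~\ref{prop:orbifolds}. In this case $T$ acts trivially on $S$, so $T$
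is the circle used to define $\cS$. We have
$-(K_S+\Delta)\sim\frac{m+1}{m}C$. Hence $K_\cS^{-1}\cong\cL^k$ has a section
which in the orbifold charts vanishes to order $m+1$ over $C$ and nowhere else.
This is a holomorphic function on $X^\circ$ with the same weight $3$ as
$\Omega$, and its divisor is $m+1$ times a smooth divisor. As $X^\circ$ is
simply connected, the function has a holomorphic $(m+1)$-th root. The root has
weight $\frac3{m+1}\leq1$, which contradicts theorem~\ref{thm:lich}.

\smallskip\noindent
\textit{Step 2.} So we are in case~(\ref{item:toric}). We may assume
$C_1^2=-e$, and we put $m_i=m_{C_i}\geq1$. The surface $\Sigma_e$ is the quotient
of $U$ by the subgroup $\{t_2=s^et_1\}$ of $(\CC^*)^3$, where $(s,t_1,t_2)$
scales $(z,w_1,w_2)$ and $C_i=\{w_i=0\}$. After taking an $m_i$-th root of $w_i$
we get an isomorphism of orbifolds
\[
\cS\cong U/H,\qquad
H=\{(s,t_1,t_2)\in(\CC^*)^3\mid t_2^{m_2}=s^et_1^{m_1}\}.
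\]
Algebraic line bundles on $U$ are trivial and units on $U$ are constant.
Therefore the line bundles on $\cS$ correspond to the characters of $H$. Let
$\varphi,\delta_1,\delta_2$ be the characters $s,t_1,t_2$, written additively,
and let $c$ be the character of $\cL$. Then
\[
m_2\delta_2=m_1\delta_1+e\varphi,\qquad 2\varphi+\delta_1+\delta_2=kc ,
\]
where the second equation expresses $K_\cS^{-1}\cong\cL^k$. Being ample, $c$ is
a combination of $\varphi$ and $\delta_2$ with positive rational coefficients.
By the first equation it is also such a combination of $\varphi$ and $\delta_1$.

In particular $c\colon H\to\CC^*$ is surjective, and
\[
X^\circ\cong(U\times\CC^*)/H\cong U/H',\qquad H'=\ker c .
\]
These are isomorphisms of orbifolds and $X^\circ$ is a manifold, so $H'$ acts
freely on $U$. Since $X^\circ$ is simply connected, $H'$ is connected. Hence
$H'\cong\CC^*$. Let $p,-a,-b$ be the restrictions of
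$\varphi,\delta_1,\delta_2$ to $H'$. They are not all zero. By the positivity
noted above we can choose the coordinate on $H'$ such that $p,a,b>0$. The second
equation gives $a+b=2p$, so $a=p-q$ and $b=p+q$ with $|q|<p$. Freeness implies
$\gcd(p,q)=1$. Therefore $X\cong X_{p,q}$, and the group $\CC^*$ defining $\cS$
acts as $H/H'\subset\TT$.

\smallskip\noindent
\textit{Step 3.} An element of $A$ preserves $C_1$, $C_2$ and all fibres. So it
acts on $S$ by a constant scaling of the fibres, in the same way as some element
of $\TT$. The two differ by an automorphism of $X^\circ$ which commutes with
$\CC^*$ and induces the identity on $S$. Outside $\Delta$ this automorphism is
given by a holomorphic function $S\setminus\supp\Delta\to\CC^*$. The function is
bounded, because $\CC^*$ acts properly on $X^\circ$ with compact quotient. So it
is constant, and $A$ acts through $\TT$.

Finally, $L$ is identified with $X^\circ/\RR_{>0}=U/(S^1\cdot H_+)$, where
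$S^1\subset H'$ and $H_+=H\cap\RR_{>0}^3$. In an $H_+$-orbit the condition
$|z|=1$ determines $s$. The remaining one-parameter group scales $w_1$ and $w_2$
with positive weights. Hence every $H_+$-orbit meets $S^3\times S^3$ exactly
once and transversally. This gives a diffeomorphism $L\cong Y^{p,q}$, which is
equivariant because $A$ is compact.
\end{proof}

\section{Cyclic quotients}
\label{sec:cyclic}
All the manifolds $Y^{p,q}$ are diffeomorphic. We now show that suitable cyclic
quotients retain some information on $p$ and $q$.

Let $\ell$ be an odd prime and $W$ a closed oriented smooth $5$-manifold with
$H_1(W;\ZZ)\cong\ZZ/\ell$ and $b_2(W)=1$. Choose a non-zero class
$\theta\in H^1(W;\FF_\ell)$. Its Bockstein $y$ generates the torsion subgroup of
$H^2(W;\ZZ)\cong\ZZ\oplus\ZZ/\ell$. Choose a class $x$ which generates
$H^2(W;\ZZ)$ modulo torsion. By Poincar\'e duality
\[
H^4(W;\ZZ)\longrightarrow\FF_\ell,\qquad
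u\longmapsto[u]:=\langle\theta\cup u,[W]\rangle
\]
is an isomorphism. We denote the first Pontryagin class by $p_1(W)$.

\begin{defn}
We call $W$ \emph{special} if $y^2=0$, $xy\neq0$ and $p_1(W)\neq0$. In this case
we set
\[
\kappa(W)=\pm\frac{[p_1(W)]^2}{[xy]}\ \in\ \FF_\ell^*/\{\pm1\}.
\]
\end{defn}

Neither notion depends on the choices. If $\theta$ is multiplied by
$c\in\FF_\ell^*$, then $[p_1(W)]$ is multiplied by $c$ and $[xy]$ by $c^2$. The
class $x$ can be replaced only by $\pm x+jy$, which changes $xy$ at most by a
sign, because $y^2=0$. Reversing the orientation changes the quotient by a sign.
So $\kappa$ is a diffeomorphism invariant.

\begin{prop}
\label{prop:kappa}
Let $\mu_\ell$ act freely on $Y^{p,q}$ by
\[
\zeta\cdot(z,w_1,w_2)=(\zeta^\alpha z,\;\zeta^\beta w_1,\;\zeta^\gamma w_2),
\qquad\alpha,\beta,\gamma\in\FF_\ell,
\]
and let $W$ be the quotient.
\begin{enumerate}
\item\label{item:value} If $W$ is special, then $\ell$ does not divide
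$pq(p^2-q^2)$ and
\[
\kappa(W)=\pm\frac{64q^2}{p^2-q^2}.
\]
\item\label{item:special} If $\ell$ does not divide $pq(p^2-q^2)$ and
$(\alpha,\beta,\gamma)=(0,a,-b)$, then $W$ is special.
\end{enumerate}
\end{prop}

\begin{proof}
The manifold $W$ is a free quotient of the $2$-connected manifold
$S^3\times S^3$ by $S^1\times\mu_\ell$. Thus $\pi_1(W)=\mu_\ell$, and first
Chern classes identify the characters of $S^1\times\mu_\ell$ with $H^2(W;\ZZ)$.
We take for $x$ and $y$ the standard characters of the two factors. Up to sign,
$\theta$ is then the homomorphism $e^{2\pi ij/\ell}\mapsto j$.

The coordinates $z_i$, $w_1$, $w_2$ are sections of line bundles with Chern
classes
\[
\chi_0=px+\alpha y,\qquad\chi_1=-ax+\beta y,\qquad\chi_2=-bx+\gamma y .
\]
The sections $(z_1,z_2)$ and $(w_1,w_2)$ have no zeros, so $\chi_0^2=0$ and
$\chi_1\chi_2=0$. The sum of the four line bundles is isomorphic to
$TW\oplus\RR^3$. Hence
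\begin{equation}
\label{eq:p1}
p_1(W)=2\chi_0^2+\chi_1^2+\chi_2^2=(\chi_1+\chi_2)^2
=\bigl((\beta+\gamma)y-2px\bigr)^2 .
\end{equation}
All these equations hold in $H^4(W;\ZZ)\cong\FF_\ell$.

Suppose that $\ell$ divides $p$. If $\alpha=0$, then $\mu_\ell\times\mu_\ell$
acts trivially on $z$ and has a non-trivial element fixing $w_1$, contrary to
freeness. So $\alpha\neq0$, and $\chi_0^2=0$ gives $y^2=0$. By \eqref{eq:p1} we
get $p_1(W)=0$. Thus $W$ is not special.

From now on $\ell$ does not divide $p$. Multiplying $\zeta$ by a suitable power
$\zeta^j\in S^1$ does not change $W$, so we may assume $\alpha=0$. Freeness then
implies $\beta\gamma\neq0$. Our two relations become
\begin{equation}
\label{eq:relations}
x^2=0,\qquad\beta\gamma\,y^2=(a\gamma+b\beta)\,xy .
\end{equation}

To compute $[xy]$ consider the circle $Z=\{z_2=w_2=0\}\subset W$. It is a
transversal zero locus, so it is Poincar\'e dual to
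$\pm\chi_0\chi_2=\pm p\gamma\,xy$. Its preimage in $Y^{p,q}$ is a circle with
coordinate $z_1^aw_1^p$, on which $\zeta$ acts by $\zeta^{p\beta}$. Going once
around $Z$ multiplies this coordinate by $e^{\pm2\pi i/\ell}$. Therefore
$\theta(Z)=\pm(p\beta)^{-1}$ and
\[
[xy]=\pm\frac1{p^2\beta\gamma}\neq0 .
\]

By \eqref{eq:relations} we have $y^2=0$ if and only if $a\gamma+b\beta=0$.
Assume this. Since $a+b=2p$ and $\beta\gamma$ are non-zero in $\FF_\ell$, both
$a$ and $b$ are non-zero, and $(\beta:\gamma)=(a:-b)$. Equation \eqref{eq:p1}
reads $p_1(W)=-4p(\beta+\gamma)\,xy$. This is non-zero if and only if $\ell$
does not divide $b-a=2q$. In that case
\[
\kappa(W)=\pm16p^2(\beta+\gamma)^2[xy]
=\pm\frac{16(\beta+\gamma)^2}{\beta\gamma}
=\pm\frac{64q^2}{p^2-q^2}.
\]
Both claims follow.
\end{proof}

\section{Examples in dimension 5}
\label{sec:examples}
Write $\nu=p/q\in\FF_\ell$. By proposition~\ref{prop:kappa} a special quotient
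determines $\nu^2-1$ up to sign. On the other hand, by
proposition~\ref{prop:field} quasi-regularity requires $4\nu^2-3$ to be a
square. This suggests the following notion.

\begin{defn}
An element $\nu\in\FF_\ell^*$ is \emph{admissible} if $4\nu^2-3$ is not a square
and $2-\nu^2$ is either zero or not a square.
\end{defn}

Note that $\pm1$ are never admissible.

\begin{lem}
\label{lem:admissible}
For every prime $\ell\geq7$ there is an admissible element.
\end{lem}

\begin{proof}
Put $f(\nu)=4\nu^2-3$ and $h(\nu)=2-\nu^2$. For $\ell=7,11,13$ we take
$\nu=3,4,3$, which gives $(f,h)=(5,0),(6,8),(7,6)$, respectively.

Let $\ell\geq17$ and let $\varepsilon$ be the Legendre symbol, with
$\varepsilon(0)=0$. We have $\sum_\nu\varepsilon(f(\nu))=-1$ and
$\sum_\nu\varepsilon(h(\nu))=-\varepsilon(-1)$. The quartic $fh$ has distinct
roots and leading coefficient $-4$. So the smooth projective model $E$ of
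$u^2=f(\nu)h(\nu)$ has genus one, with $1+\varepsilon(-1)$ rational points at
infinity. By the Hasse bound
\[
\sum_{\nu\in\FF_\ell}\bigl(1-\varepsilon(f(\nu))\bigr)
\bigl(1-\varepsilon(h(\nu))\bigr)
=\#E(\FF_\ell)\geq(\sqrt\ell-1)^2>8 .
\]
The term for $\nu=0$ is at most $4$, and the zeros of $f$ contribute at most $4$
together. So there is a further positive term, and its index is admissible.
\end{proof}

\begin{thm}
\label{thm:main}
Let $n>1$ be coprime to $30$. There is a closed $5$-manifold $M$ with
fundamental group $G\times\ZZ/n$ and universal cover $S^2\times S^3$ which has
the following properties.
\begin{enumerate}
\item $M$ admits a Sasaki--Einstein structure.
\item Every Sasaki--Einstein structure on $M$ is irregular.
\item For every Sasaki--Einstein metric $g$ on $M$ the number $\vol(M,g)/\pi^3$
generates a real quadratic field in which all prime divisors of $n$ are inert.
\end{enumerate}
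\end{thm}

\begin{proof}
\textit{Step 1.} Choose coprime integers $p>q>0$ such that
\begin{itemize}
\item $ab=p^2-q^2$ is coprime to $30$,
\item for every prime $\ell$ dividing $n$ we have $\ell\nmid q$, and $p/q$ is
admissible in $\FF_\ell$.
\end{itemize}
By lemma~\ref{lem:admissible} and the Chinese remainder theorem this is possible
with $q=1$ and $p$ divisible by $30$. Admissible elements differ from $0$ and
$\pm1$, so $n$ is coprime to $pqab$.

Let $G\times\mu_n$ act on $Y^{p,q}$ by
\[
(\sigma,\zeta)\cdot(z,w_1,w_2)=(\sigma z,\;\zeta^aw_1,\;\zeta^{-b}w_2).
\]
We claim that this action is free. Suppose that $(\sigma,\zeta)$ composed with
$t\in S^1$ fixes a point of $S^3\times S^3$. Then $t^{-p}$ is an eigenvalue of
$\sigma$, so $t^{60p}=1$. If $w_1\neq0$, then $(\zeta/t)^a=1$. As $a$ is coprime
to $60pn$, this forces $\zeta=t$. If $w_2\neq0$, we get $\zeta=t^{-1}$ in the
same way. Since $n$ is coprime to $60p$, both cases give $\zeta=t=1$. Now
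$\sigma z=z$ implies $\sigma=1$.

We set $M=Y^{p,q}/(G\times\mu_n)$. By theorem~\ref{thm:ypq} it has the stated
fundamental group and universal cover, and it inherits a Sasaki--Einstein
structure.

\smallskip\noindent
\textit{Step 2.} Now consider an arbitrary Sasaki--Einstein structure on $M$,
with metric $g$, and lift it to the universal cover $L$. The deck group
$G\times\mu_n$ acts freely by automorphisms of the lifted structure. We apply
theorem~\ref{thm:classification} with $B=\mu_n$. It shows that the cone is some
$X_{p',q'}$, on which both the Reeb flow and $\mu_n$ act through $\TT$. It also
gives a $\mu_n$-equivariant diffeomorphism $L\cong Y^{p',q'}$.

Let $\ell$ be a prime dividing $n$, and put $W=L/\mu_\ell$. The action of
$\mu_\ell$ on $Y^{p',q'}$ has the form considered in
proposition~\ref{prop:kappa}, because the homomorphism $(\CC^*)^3\to\TT$ splits.
So the proposition applies to both descriptions
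\[
Y^{p,q}/\mu_\ell=W\cong Y^{p',q'}/\mu_\ell .
\]
The first one shows that $W$ is special. The second one then shows that $\ell$
does not divide $p'q'$. For $\nu=p/q$ and $\nu'=p'/q'$ in $\FF_\ell^*$ we get
\[
\pm\frac{64}{\nu^2-1}=\kappa(W)=\pm\frac{64}{\nu'^2-1}.
\]
Hence $\nu'^2=\nu^2$ or $\nu'^2=2-\nu^2$. The second alternative is impossible,
as $\nu$ is admissible and $\nu'\neq0$. Therefore
\[
4p'^2-3q'^2\equiv q'^2(4\nu^2-3)\pmod\ell
\]
is not a square modulo $\ell$. So $\QQ(\sqrt{4p'^2-3q'^2})$ is a real quadratic
field in which $\ell$ is inert. Since $\vol(L)=120n\cdot\vol(M,g)$, the
remaining claims follow from proposition~\ref{prop:field}.
\end{proof}

\begin{cor}
There are infinitely many homotopy types of closed Sasaki--Einstein
$5$-manifolds represented by manifolds without any quasi-regular
Sasaki--Einstein structure. None of these manifolds is a Seifert bundle over a
K\"ahler--Einstein log del Pezzo orbifold with Chern class a positive multiple
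of the orbifold anticanonical class.
\end{cor}

\begin{proof}
Different values of $n$ give different fundamental groups. A Seifert bundle as
in the statement carries a quasi-regular Sasaki--Einstein structure
(\cite{BG00}, \cite{Kol05}).
\end{proof}

\begin{exmp}
For $n=7$ we may take $(p,q)=(6,5)$, since $ab=11$ and $6/5=-3$ in $\FF_7$. Then
$M$ is the quotient of $S^3\times S^3$ by the action
\[
(t,\sigma,\zeta)\cdot(z,w_1,w_2)
=(t^6\sigma z,\;t^{-1}\zeta w_1,\;t^{-11}\zeta^3w_2)
\]
of $S^1\times G\times\mu_7$. Its fundamental group has order $840$. The metric
coming from theorem~\ref{thm:ypq} has volume
\[
\frac{\pi^3}{840}\cdot\frac{126+23\sqrt{69}}{3564},
\]
and $69\equiv-1$ is indeed not a square modulo $7$.
\end{exmp}

\begin{rem}
The fundamental group and the universal cover alone do not force irregularity.
Let $G\times\mu_n\subset\mathrm{U}(2)$ act on the coordinate $z$ of $Y^{1,0}$.
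For $n$ coprime to $30$ this action is free, and the quotient is a quasi-regular
Sasaki--Einstein manifold.
\end{rem}

We close by explaining why a non-trivial fundamental group is needed. This is a
combination of known results.

\begin{prop}
A closed simply connected $5$-manifold $L$ with a Sasaki--Einstein structure
also admits a quasi-regular one.
\end{prop}

\begin{proof}
We may assume that the given structure is irregular, so $\dim T\geq2$. Then a
quotient orbifold has a non-trivial $\CC^*$-action, which preserves every
component $C$ of $\Delta$. Either $C$ is an orbit closure, or it is fixed
pointwise and $S$ is birational to $C\times\PP^1$. As $S$ is rational, $C$ is
rational in both cases.

By \cite{Kol05} the torsion subgroup of $H_2(L;\ZZ)$ is
$\bigoplus_C(\ZZ/m_C)^{2g(C)}$, so it vanishes. Moreover $L$ is spin. By Smale's
classification \cite{Sma62} it is $S^5$ or a connected sum of copies of
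$S^2\times S^3$. All these manifolds carry quasi-regular Sasaki--Einstein
structures (\cite{BGN03}, \cite{Kol07}, see also \cite[Ch.~11]{BG08}).
\end{proof}

\end{document}
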